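# Blowdowns and flips are stable singularities of the Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all Feldman–Ilmanen–Knopf shrinkers, in every dimension, and all the Calabi-symmetric Kähler–Ricci shrinkers modelling standard flips are strictly linearly stable under arbitrary Riemannian perturbations. Each is therefore the singularity model of a $C^0$-open set of Ricci flows on closed manifolds. Previously only one nonflat asymptotically conical shrinker was known to be stable. We also show that some closely related Kähler shrinkers with $b_2=1$ are unstable.

## 1. Introduction

Let $(M,g,f)$ be a shrinker with bounded curvature, normalized by $\operatorname{Ric}+\nabla^2f=g$. The operator $L=\Delta_f+2\operatorname{Rm}$ on symmetric 2-tensors has discrete spectrum in $L^2(e^{-f})$. It commutes with $\operatorname{div}_f^*\operatorname{div}_f$, and $L\operatorname{Ric}=2\operatorname{Ric}$, $\operatorname{div}_f\operatorname{Ric}=0$ [CZ, CM2].

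The shrinker is **strictly linearly stable** if every eigentensor of $L$ with nonnegative eigenvalue and $\operatorname{div}_fh=0$ is a multiple of $\operatorname{Ric}$. This says that the second variation of Perelman's entropy [CHI] is negative modulo scaling and diffeomorphisms.

### Previous results

Isenberg, Knopf and Šešum [IKS] asked which singularity models are stable, and whether non-Kähler flows can be attracted to Kähler ones. They conjectured that this happens for the four-dimensional blowdown shrinker of [FIK].

Naff and Ozuch [NO1] proved that this shrinker is strictly linearly stable, using self-duality and harmonic analysis on $S^3$. Shin [Sh] and Kim–Ozuch [KO] proved that it is dynamically stable. Kim and Ozuch note that their argument applies to any linearly stable nonflat asymptotically conical shrinker, but that no other example is known. For mean curvature flow of hypersurfaces, only spheres and cylinders are stable [CM1].

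In higher dimensions, blowdowns and flips are known to occur along Kähler–Ricci flows with symmetry [GS, SY]. Every asymptotically conical shrinker occurs for specially tuned initial data [St]. The known instability criterion for Kähler shrinkers [CHI, HM, NO2] requires $b_2\ge2$.

### New results

For positive integers with $kr\le m$, let $M_{m,r,k}$ be the total space of $\mathcal O(-k)^{\oplus r}\to\mathbb P^m$. Give it the asymptotically conical Kähler–Ricci shrinker constructed in [FIK] for $r=1$ and in [Li] in general.

- For $r=k=1$ it models the blowdown of a divisor to a smooth point.
- For $r=1$, $k\geq 2$ it models the contraction to $\mathbb C^{m+1}/\mathbb Z_k$.
- For $k=1$, $r\ge2$ it models the contraction in a standard flip [Li, So].

**Theorem A.** *If $k=1$ or $r=1$, then $M_{m,r,k}$ is strictly linearly stable.*

The case $m=1$ is [NO1], and all other cases are new. In real dimension $2d\geq4$ the theorem gives $d+\lfloor d/2\rfloor-2$ stable models.

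**Theorem B.** *Let $(M,\bar g,f)$ be a shrinker from Theorem A, and put $\Omega_R=\{f\le R\}$. There are $\delta,\vartheta>0$ with the following property. Let $(X,\hat g)$ be a closed manifold of the same dimension containing an isometric copy of $(\Omega_R,\bar g)$, where $R\ge1/\delta$, with $|\operatorname{Rm}|\le\delta$ elsewhere. Let $g_0$ be any smooth metric with $|g_0-\hat g|_{\hat g}<\delta$.*

*Then the Ricci flow $g(t)$ from $g_0$ has a Type I singularity at a finite time $T$. There are embeddings $\psi_t$ into $X$, of sets exhausting $M$, such that*
$$\Big\|\frac{\psi_t^*g(t)}{2(T-t)}-\bar g\Big\|_{C^j(K)}\le C_{j,K}(T-t)^\vartheta\qquad(t\to T)$$
*for all $j$ and all compact $K\subset M$. Moreover $\psi_t^{-1}(p)$ stays bounded for some $p\in X$. Modulo diffeomorphisms, $g(t)$ converges smoothly away from the zero section.*

*Such a metric $\hat g$ exists on every closed manifold containing an open set diffeomorphic to $M$.*

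Thus the behaviour conjectured in [IKS] occurs in every even dimension at least four: open sets of Riemannian flows become Kähler at the singularity, at a rate that breaks scale invariance. The theorem applies, for instance, to $Y\#\overline{\mathbb P^d}$ for every closed $2d$-manifold $Y$. In even dimensions at least eight, flip singularities cannot be perturbed away, although their cones are not even topological orbifolds. We do not address continuation past time $T$.

Stability does not follow merely from being Kähler with $b_2=1$.

**Theorem C.** *For each $k\ge2$ and all large $r$, the shrinker $M_{kr,r,k}$ is linearly unstable. The unstable direction is a non-closed $(1,1)$-form.*

### Method

The condition $\operatorname{div}_fh=0$ makes the eigenvalue equation triangular with respect to the fibration over $\mathbb P^m$. The main block preserves the cone $\{\operatorname{tr}h\ge0,\ h|_{\rm fibre}\le0\}$, and the indefinite tensor $\operatorname{Ric}$ lies inside this cone. This restores a maximum principle, in the spirit of Hamilton's, with barriers built from $\operatorname{Ric}$. The modes it misses are handled by a Bochner inequality for $(1,2)$-forms.

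## 2. The solitons

Throughout §§2–6 assume $m\ge2$. Put
$$n=m+1,\qquad d=m+r,\qquad \kappa=n/k,\qquad a=\kappa-r>0.$$
Let $\omega_B$ be the curvature form of $\mathcal O(k)$, so that $\operatorname{Ric}\omega_B=\kappa\omega_B$. Let $u$ be the logarithm of the squared fibre norm.

The metric is $a\omega_B+i\partial\bar\partial\Phi(u)$. Set $t=\Phi'\in[0,\infty)$, $\phi(t)=\Phi''$ and $\tau=t+a$. From now on primes denote $d/dt$. The potential is $f=\mu\tau$. With
$$\rho_0=\phi',\qquad\rho_1=\phi/\tau,\qquad\rho_2=\phi/t,\qquad\varpi=\tau^mt^{r-1}e^{-\mu t},$$
the soliton equation is $(\varpi\phi)'=(r-t)\varpi$, that is,
$$\rho_0+m\rho_1+(r-1)\rho_2-\mu\phi=r-t.\tag{1}$$
Here $\phi(0)=0$, $\phi'(0)=1$, and $\mu>0$ is determined by $\int_0^\infty(r-t)\varpi\,dt=0$.

The weighted measure is proportional to $\varpi\,dt$. On functions of $t$,
$$-\tfrac12\Delta_f=\mathcal D:=-\phi\,\partial_t^2-(r-t)\partial_t .$$

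**Lemma 1.** *There are positive numbers $b_0=1/\mu,b_1,\dots,b_m$ and $e_j=ab_{j-1}-b_j$ ($1\le j\le m+1$, with $b_{m+1}=0$) such that*
$$x_0:=\mu\rho_0-1=\mu\sum_{j\geq2}(j-1)e_j\tau^{-j},\qquad x_1:=1-\mu\rho_1=\mu\sum_{j\geq1} e_j\tau^{-j},$$
$$x_2:=\mu\rho_2-1=\mu\sum_{j\ge1}b_j\tau^{-j},\qquad \mathsf s:=mx_1-x_0-(r-1)x_2=\mu^2\sum_{j\ge1}e_{j+1}\tau^{-j}.$$
*Moreover $k<\mu<d/r$.*

*Proof.* The function $e^{\mu t}\varpi\phi$ is a polynomial of degree $m+r$ divisible by $t^r$. Hence $\rho_2=\sum_{j=0}^mb_j\tau^{-j}$, and the expansions of $\rho_1,\rho_0$ follow. Comparing coefficients in (1) gives $b_0=1/\mu$ and
$$\mu e_1=\kappa-d/\mu,\qquad(m+1-j)e_j=(r-1)b_j+\mu e_{j+1}\quad(1\le j\le m).\tag{2}$$
This also gives the formula for $\mathsf s$. By downward induction, all $e_j$ and $b_j$, including $b_0$, are positive multiples of $b_m$. So all are positive. Finally $e_1>0$ gives $\mu>d/\kappa\ge k$, and $\mu b_1=d/\mu-r>0$. ∎

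**Lemma 2.** *If $k=1$, then $\mu>2d/(d+1)$ and $e_j\ge b_j$ for all $j\ge1$.*

*Proof.* Let $\mathbb E$ be the average with respect to $\varpi\,dt$, and put $\sigma=t+\tau$. Then $\mathbb E\sigma=d+1$. The identity $\int(\varpi t\tau/\sigma)'dt=0$ reads
$$2d-\mu(d+1)=a^2\,\mathbb E\big[(2-\mu)\sigma^{-1}-2\sigma^{-2}\big].$$
Jensen's inequality gives $\mathbb E\sigma^{-2}>\mathbb E\sigma^{-1}/(d+1)$. So $\varepsilon=\frac{2d}{d+1}-\mu$ satisfies $(d+1)\varepsilon<a^2\mathbb E[\sigma^{-1}]\varepsilon$. Since $a^2\mathbb E\sigma^{-1}<a<d+1$, we get $\varepsilon<0$.

By (2), this says that $q_1>1$, where $q_j=e_j/b_j$. Also by (2),
$$(m+1-j)q_j=r-1+\mu a\,\frac{q_{j+1}}{1+q_{j+1}},\qquad q_{m+1}=\infty.\tag{3}$$
Downward induction shows that $q_j$ increases with $j$. ∎

### Curvature

Write $T^{1,0}M=V\oplus H$, where $V$ is tangent to the fibres. Off the zero section write $V=\mathbb CE\oplus V_\perp$, where $E=\nabla^{1,0}t$ is the Euler field.

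We use adapted unitary frames. The indices $i,j,l$ are vertical, $\alpha,\beta,\gamma$ are horizontal, and capitals are arbitrary. The index $0$ denotes $E/\sqrt\phi$.

On $\mathbb CE,H,V_\perp$, the eigenvalues of $\nabla E$ are $\rho_0,\rho_1,\rho_2$, and those of $\operatorname{Ric}$ are $-x_0,x_1,-x_2$. We write $\rho_{(I)}$ and $x_{(I)}$ for the values belonging to the index $I$.

By the usual formulas for the Calabi ansatz, the only nonzero curvature components are $K_{IJ}=R_{I\bar IJ\bar J}=R_{I\bar JJ\bar I}$. For $i,j\ne0$,
$$K_{00}=A,\quad K_{0\alpha}=-B_1,\quad K_{0i}=B_2,\quad K_{i\alpha}=-B_3,$$
$$K_{\alpha\beta}=(1+\delta_{\alpha\beta})C_1,\qquad K_{ij}=(1+\delta_{ij})C_2,$$
where
$$A=-\phi'',\quad B_1=\rho_1',\quad B_2=-\rho_2',\quad B_3=\frac{\rho_2}\tau,\quad C_1=\frac{1/k-\rho_1}\tau,\quad C_2=\frac{1-\rho_2}t .$$
By Lemma 1 these six functions are positive. In particular the fibres, which are totally geodesic, have nonnegative bisectional curvature. Also $\rho_1<\rho_0\le\rho_2\le1$, and $B_2\le C_2$ because $\rho_2$ is convex.

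We have $(x_0,x_1,x_2)'=-\mu(A,B_1,B_2)$, together with
$$x_0+x_1=\mu\tau B_1,\qquad x_2-x_0=\mu tB_2.$$
Differentiating (1) gives the following form of $L\operatorname{Ric}=2\operatorname{Ric}$:
$$\begin{aligned}
(\mathcal D+1)x_1&=nC_1x_1+(r-1)B_3x_2+B_1(x_0+x_1-1),\\
(\mathcal D+1)x_2&=rC_2x_2+mB_3x_1+B_2(x_0-x_2-1),\\
(\mathcal D+2)x_0&=A(x_0-1)+2mB_1x_1+2(r-1)B_2x_2 .
\end{aligned}\tag{4}$$

## 3. The eigenvalue equation

Put $\mathcal L=-\frac12L$, and complexify. All integrals and adjoints are weighted by $e^{-f}$. Fix an eigentensor with
$$\mathcal Lh=\lambda h,\qquad\lambda\le0,\qquad\operatorname{div}_fh=0 .$$
We must show that $h\in\mathbb C\operatorname{Ric}$.

The function $|h|$ is a subsolution of $-\frac12\Delta_f-C$, and $\tau^{C+1}$ is a supersolution outside a compact set. Comparison and local elliptic estimates show that $h$ and its derivatives grow at most polynomially. This justifies the integrations by parts below.

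We may assume that $h$ lies in one isotypic component of $U(n)$. It then has a weight $w\in\mathbb Z$, meaning $(\operatorname{Lie}_E-\operatorname{Lie}_{\bar E})h=wh$. On a component $T_{I\dots\bar J\dots}$ of any tensor of weight $w$, in a frame parallel along a ray,
$$\nabla_0=\sqrt\phi\Big(\partial_t+\frac{\hat w}{2\phi}\Big),\qquad\nabla_{\bar0}=\sqrt\phi\Big(\partial_t-\frac{\hat w}{2\phi}\Big),\qquad\hat w=w-\sum\rho_{(I)}+\sum\rho_{(J)}.\tag{5}$$

### 3.1 Splitting into types

Let $\Box$ and $\bar\Box$ be the weighted $\partial$- and $\bar\partial$-Laplacians. They differ from the unweighted ones by $\mu\operatorname{Lie}_E$ and $\mu\operatorname{Lie}_{\bar E}$. So $\Box=\bar\Box+\mu w$ in weight $w$, and both commute with $\partial,\bar\partial$ and their adjoints.

Let $\nabla',\nabla''$ be the $(1,0)$ and $(0,1)$ parts of $\nabla$. The Bochner–Kodaira formulas are
$$\bar\Box=\nabla''^*\nabla''+q\ \text{ on }(0,q)\text{-forms},\qquad\bar\Box=\nabla''^*\nabla''+q-\mathcal R\ \text{ on }(1,q)\text{-forms}.\tag{6}$$
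Here $(\mathcal Rh)_{I\bar J}=R_{I\bar JK\bar L}h_{L\bar K}$, summed over the antiholomorphic slots when $q\ne 1$. Identify Hermitian tensors with $(1,1)$-forms. On these, as in [HM, NO2],
$$\mathcal L+1=\tfrac12(\Box+\bar\Box)=\bar\Box+\tfrac12\mu w.\tag{7}$$

**Lemma 3.** *Each of $h^{2,0},h^{1,1},h^{0,2}$ is a divergence-free eigentensor.*

*Proof.* The operator $\mathcal L$ preserves types. Consider the $(1,0)$-form $\zeta=\nabla''^*h^{1,1}=-\nabla'^*h^{2,0}$, which is $\pm\bar\partial^*h^{1,1}$. By (7), $\bar\Box\zeta=\nu\zeta$ and $\Box\zeta=\nu'\zeta$ with $\nu+\nu'\le2$.

Suppose $\zeta\ne0$. Since
$$\|\zeta\|^2=\langle h^{1,1},\nabla''\zeta\rangle=-\langle h^{2,0},\nabla'\zeta\rangle,$$
neither derivative vanishes. So (6) and its conjugate give $\nu>0$ and $\nu'>1$. Hence $\nu<1$ and $\nu'<2$.

As $\Box\ge2$ on $(2,0)$-forms, $\partial\zeta=0$. Thus $\partial^*\zeta\ne0$, and $\bar\partial\partial^*\zeta$ is a nonzero $(0,1)$-form with $\bar\Box$-eigenvalue $\nu<1$. This contradicts (6). So $\zeta=0$. Apply the same argument to $\bar h$. ∎

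We may therefore assume that $h$ has type $(2,0)$ or $(1,1)$.

### 3.2 The triangular system

Put $\ell=\log\tau$ and $B_0=|\partial\ell|^2=\phi/\tau^2$. Let $\mathsf B=(\ell_{i\bar j})=\operatorname{diag}(B_1,B_3,\dots,B_3)$.

Write $\nabla=D+S$, where $D$ preserves $V\oplus H$. The tensor $S$ vanishes in vertical directions. On covectors its nonzero components are
$$(S_\gamma\sigma)_i=-\ell_i\sigma_\gamma,\qquad(S_{\bar\gamma}\sigma)_\alpha=\delta_{\alpha\gamma}\ell_{\bar l}\sigma_l,$$
and their conjugates. The stabilizer $U(m)$ of a point acts trivially on $V$ and in the standard way on $H$, which forces $\operatorname{div}^DS=0$. Therefore
$$\mathcal L=-\tfrac12\Delta^D_f-S_\gamma\nabla_{\bar\gamma}-S_{\bar\gamma}\nabla_\gamma+\Sigma-\operatorname{Rm},\qquad\Sigma=\tfrac12(S_\gamma S_{\bar\gamma}+S_{\bar\gamma}S_\gamma).$$
Directly from the definition,
$$\begin{aligned}
(\Sigma h)_{ij}&=-\tfrac m2(\ell_i\ell_{\bar l}h_{lj}+\ell_j\ell_{\bar l}h_{il}),\\
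(\Sigma h)_{i\alpha}&=-(\tfrac m2+1)\ell_i\ell_{\bar l}h_{l\alpha}-\tfrac12B_0h_{i\alpha},\\
(\Sigma h)_{i\bar j}&=-\tfrac m2(\ell_i\ell_{\bar l}h_{l\bar j}+\ell_{\bar j}\ell_lh_{i\bar l})+\ell_i\ell_{\bar j}h_{\gamma\bar\gamma},\\
(\Sigma h)_{i\bar\alpha}&=-\tfrac m2\ell_i\ell_{\bar l}h_{l\bar\alpha}-\tfrac12B_0h_{i\bar\alpha}.
\end{aligned}$$

The divergence condition says $\nabla_{\bar\gamma}h_{\gamma\,\cdot}=-(D_{\bar l}-f_{\bar l})h_{l\,\cdot}$, and similarly for antiholomorphic slots. We use it to eliminate the horizontal divergences. Define, on a vertical slot,
$$(\mathcal N\sigma)_i=-\ell_i\big(D_{\bar l}-f_{\bar l}+\tfrac m2\ell_{\bar l}\big)\sigma_l .$$

For type $(2,0)$, with $P=(h_{ij})$ and $\xi=(h_{i\alpha})$, we obtain
$$\lambda P=-\tfrac12\Delta_f^DP+\mathcal N_1P+\mathcal N_2P+R_{i\bar lj\bar l'}P_{ll'},\tag{8}$$
$$\lambda\xi=-\tfrac12\Delta_f^D\xi+\mathcal N\xi+\tfrac12B_0\xi-2\mathsf B\xi\qquad\text{if }P=0.\tag{9}$$
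Here $\mathcal N_1,\mathcal N_2$ act on the two slots. In (9) we used $\nabla_\alpha h_{il}=-\ell_i\xi_{l\alpha}-\ell_l\xi_{i\alpha}$.

For type $(1,1)$, with $\theta=h_{I\bar I}$, $P=(h_{i\bar j})$ and $\xi=(h_{i\bar\alpha})$, we obtain
$$\lambda\theta=-\tfrac12\Delta_f\theta-x_1\theta+(x_1\delta_{ij}-R_{j\bar i})P_{i\bar j},\tag{10}$$
$$\lambda P=-\tfrac12\Delta_f^DP+\mathcal NP+\bar{\mathcal N}P-R_{i\bar jl\bar l'}P_{l'\bar l}+(\ell_{i\bar j}+\ell_i\ell_{\bar j})(\theta-\operatorname{tr}P),\tag{11}$$
$$\lambda\xi=-\tfrac12\Delta_f^D\xi+\mathcal N\xi+\tfrac12B_0\xi+\mathsf B\xi\qquad\text{if }P=0.\tag{12}$$
In (12) we used $\nabla_{\bar\alpha}h_{i\bar l}=-\ell_{\bar l}\xi_{i\bar\alpha}$.

The adjoint of $D_l$ is $-(D_{\bar l}-f_{\bar l}+m\ell_{\bar l})$. Hence
$$\operatorname{Re}\langle\mathcal N\sigma,\sigma\rangle=\int\tfrac m2B_0|\sigma_0|^2+\langle\mathsf B\sigma,\sigma\rangle+\operatorname{Re}\big(\ell_{\bar i}D_l\sigma_i\,\overline{\sigma_l}\big).\tag{13}$$

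## 4. Tensors of type (2,0) vanish

In §§4–5 assume $k=1$ or $r=1$.

**The vertical block.** Pair (8) with $P$. The curvature term is nonnegative, and
$$\tfrac12|D_lP_{ij}|^2+2\operatorname{Re}(\ell_{\bar i}D_lP_{ij}\overline{P_{lj}})\ge-2B_0|P|^2.$$
So (13) gives
$$\lambda\|P\|^2\ge\int\big(2B_1+(m-2)B_0\big)|P_{0\,\cdot}|^2+2(B_3-B_0)|P_{\perp\,\cdot}|^2 .$$
Both coefficients are positive, so $P=0$.

**The mixed block.** At a fixed point and vector of the fibre, $\xi$ is an $\mathcal O(kw)$-valued $(1,0)$-form on $(\mathbb P^m,\omega_B)$. For such forms $\|\nabla'\xi\|^2-\|\nabla''\xi\|^2=(mw-\kappa)\|\xi\|^2$. So the horizontal part of $-\frac12\Delta^D$ is at least $\Lambda/\tau$, where
$$\Lambda=\tfrac12|mw-\kappa| .$$

Pair (9) with $\xi$. The vertical derivative terms and $\frac12B_0|\xi|^2$ combine into
$$\tfrac12|D_l\xi_i+\ell_i\xi_l|^2+\tfrac12|D_{\bar l}\xi_i|^2.$$
Keep only $l=0$, and use (5) together with $|X|^2+|Y|^2\ge\frac12|X-Y|^2$. This gives
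$$\lambda\|\xi\|^2\ge\int\tau^{-1}\big(U_0|\xi_0|^2+U_\perp|\xi_\perp|^2\big),$$
where
$$U_0=\frac{(w-\rho_0)^2}{4\rho_1}+\Lambda-\rho_0+\Big(1+\frac m2\Big)\rho_1,\qquad U_\perp=\frac{(w-\rho_1-\rho_2)^2}{4\rho_1}+\Lambda-\rho_2 .$$
The second term is present only if $r\ge2$, and then $k=1$. Both functions are positive for $t>0$ if $\Lambda\ge1$. We now treat each weight.

- **$w\le-1$.** Then $\Lambda\ge1$.

- **$w=0$.** The inequality $\rho_0^2/(4\rho_1)+\rho_1\geq\rho_0$ gives $U_0>0$. If $r\ge2$, then $\Lambda=\kappa/2>1$.

- **$w\ge2$.** In the same way $U_0>w-2\rho_0\ge0$. If $r\ge2$, then $\Lambda\ge\frac12$, and Lemma 2 gives $\rho_1+\rho_2\le2/\mu<5/4$. Hence $U_\perp\ge w+\Lambda-2(\rho_1+\rho_2)>0$.

- **$w=k=1$.** Since $P=0$, the form $\xi$ is divergence-free on $\mathbb P^m$. Commuting derivatives there gives $\int\nabla_\gamma\xi_\alpha\overline{\nabla_\alpha\xi_\gamma}=-m\|\xi\|^2$. So $\|\nabla'\xi\|^2\ge m\|\xi\|^2$, and we may replace $\Lambda$ by $m/2\ge1$.

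The remaining case is $w=r=1$ and $k\ge2$. Expand $\xi$ in eigenforms of the horizontal operator. Their eigenvalues are $\frac12(m-\kappa)+c$ with $c\ge0$. With $\hat w=1-\rho_0-\rho_1$, each coefficient $z(t)$ satisfies
$$\lambda z=\mathcal Dz-\rho_1z'+\Big(\frac{\hat w^2}{4\phi}+\frac{\hat w+m-\kappa+2c}{2\tau}+\mu\rho_1-\frac{m-1}2B_0-2B_1\Big)z .$$
Put $z=y\exp\int_0^t\hat w/(2\phi)$. The factor is smooth because $\hat w(0)=0$. Using (1), the equation becomes
$$\lambda y=\mathcal Oy+\frac c\tau y,\qquad\mathcal O=\mathcal D-(1-\rho_0)\partial_t+\frac\mu2-x_1-2B_1 .$$
By (4), the identity $nC_1=x_1+B_1$, and $\mu>k\geq 2$,
$$\mathcal Ox_1=(\mu-2)\big(B_1+\tfrac12x_1\big)>0 .$$
Thus the Sturm–Liouville operator $\mathcal O$ has a positive strict supersolution. Its weight decays exponentially and its leading coefficient vanishes at $t=0$, so there are no boundary terms. Barta's inequality gives $y=0$.

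Hence $\xi=0$ in all cases.

**The horizontal block.** Now $\lambda\|h\|^2\ge\int2C_1|h|^2$, so $h=0$.

## 5. Tensors of type (1,1)

Write $M=(S^{2m+1}\times\mathbb C^r)/S^1$. Then $\theta$ and $P$ are functions on $S^{2m+1}$ with values in tensors on the fibre $F=\mathbb C^r$. They vanish unless the isotypic type of $h$ is $\mathcal H_{p,q}$, the space of spherical harmonics of bidegree $(p,q)$, with $p-q=kw$.

In that case the horizontal part of $-\frac12\Delta^D$ acts on $\theta$ and $P$ as $\Lambda/\tau$, where now
$$\Lambda=\frac1k\Big(pq+\frac m2(p+q)\Big).$$
In particular $\Lambda\ge\kappa$ when $p,q\ge1$.

### 5.1 A maximum principle

**Proposition 4.** *If $p,q\ge1$, then $\theta=0$ and $P=0$.*

*Proof.* Restrict (10) and (11) to one fibre, and write them as $\mathcal M(\theta,\Pi)=0$ with $\Pi=-P$. Let $\Delta^F$ be the fibre Laplacian weighted by $\tau^me^{-f}$. The two components of $\mathcal M$ are
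$$\begin{aligned}
\mathcal M_1&=\big(-\tfrac12\Delta^F+\tfrac\Lambda\tau-\lambda-x_1\big)\theta-(x_1\delta_{ij}-R_{j\bar i})\Pi_{i\bar j},\\
\mathcal M_2&=\big(-\tfrac12\Delta^F+\tfrac\Lambda\tau-\lambda+\mathcal N+\bar{\mathcal N}\big)\Pi-R_{i\bar jl\bar l'}\Pi_{l'\bar l}-(\ell_{i\bar j}+\ell_i\ell_{\bar j})(\theta+\operatorname{tr}\Pi).
\end{aligned}$$
The operator is real, so we may take $\theta$ real and $\Pi$ Hermitian.

*Step 1. If a pair satisfies $\theta\ge0$, $\Pi\ge0$ and $\mathcal M(\theta,\Pi)>0$, then $\theta>0$ and $\Pi>0$.*

At a zero of $\theta$ we would have $\mathcal M_1\le0$, because $x_1g-\operatorname{Ric}>0$ on $V$.

Suppose $v$ is a null vector of $\Pi$ at some point. Extend it so that $D_{\bar l}v=0$ and $D_lv=\ell_v\mathbf e_l$ at that point, where $\mathbf e_l$ is the frame. The function $\Pi(v,\bar v)$ has a minimum there, so
$$0\le\tfrac12(\Delta^F\Pi)(v,\bar v)+2\operatorname{Re}\big(\ell_vD_{\bar l}\Pi_{l\bar v}\big)+|\ell_v|^2\operatorname{tr}\Pi .$$
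The middle term equals $-(\mathcal N\Pi+\bar{\mathcal N}\Pi)(v,\bar v)$. The last term is cancelled exactly by the term $\ell_i\ell_{\bar j}\operatorname{tr}\Pi$ in $\mathcal M_2$. Therefore
$$\mathcal M_2(v,\bar v)\le-R_{v\bar vl\bar l'}\Pi_{l'\bar l}-\ell_{v\bar v}(\theta+\operatorname{tr}\Pi)-|\ell_v|^2\theta\le0 ,$$
using $\mathsf B>0$ and the nonnegative bisectional curvature of $F$. This is a contradiction.

*Step 2. A barrier.*

The Ricci tensor corresponds to the positive pair $\mathbf R=(\mathsf s,\operatorname{diag}(x_0,x_2,\dots,x_2))$. It solves the system with $\Lambda=0$ and $\lambda=-1$. So for $y=y(t)$,
$$\mathcal M(y\mathbf R)=\Big(\mathcal Dy+\big(\tfrac\Lambda\tau-\lambda-1\big)y\Big)\mathbf R-2\phi y'\Big(\mathsf s',\operatorname{diag}\big(\tfrac{(\tau x_0)'}\tau,x_2',\dots,x_2'\big)\Big).$$
By Lemma 1, the functions $\mathsf s$, $\tau x_0$ and $x_2$ have negative derivatives. Also $(\mathcal D+\kappa/\tau-1)\tau=0$.

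Choose $N>1$ so large that $(\theta,\Pi)=o(\tau^N\mathbf R)$ at infinity. For large $K$, the function $(\mathcal D+\kappa/\tau-1)(K+\tau^N)$ is positive near $t=0$ and near infinity. Put
$$y=\tau+\epsilon(K+\tau^N).$$
On the remaining compact subinterval of $(0,\infty)$, the term containing $\phi y'$ dominates when $\epsilon$ is small. Since $\Lambda\ge\kappa$ and $\lambda\le0$, we get $\mathcal M(y\mathbf R)>0$ everywhere.

*Step 3.* Let $c\ge0$ be the least number with $cy\mathbf R-(\theta,\Pi)\ge0$. If $c>0$, this pair degenerates at some point, contradicting Step 1. So $(\theta,\Pi)\le0$. The same holds for $-(\theta,\Pi)$. ∎

**Proposition 5.** *If $\theta=0$ and $P=0$, then $h=0$.*

*Proof.* Pair (12) with $\xi$, use (13), and complete the square as in §4. This gives $\lambda\|\xi\|^2\ge2\int\langle\mathsf B\xi,\xi\rangle$, so $h_{i\bar\alpha}=0$. By conjugation $h_{\alpha\bar i}=0$.

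Thus $h$ is horizontal. It is a family of trace-free, divergence-free, $\mathcal O(kw)$-valued tensors on $(\mathbb P^m,\omega_B)$. Commuting derivatives there gives
$$\int\nabla_\gamma h_{\alpha\bar\beta}\overline{\nabla_\alpha h_{\gamma\bar\beta}}=-\Big(\frac mk-w\Big)\|h\|^2 .$$
So $\|\nabla'h\|^2\ge(\frac mk-w)\|h\|^2$. Similarly $\|\nabla''h\|^2\ge(\frac mk+w)\|h\|^2$. On $M$ this yields
$$\lambda\|h\|^2\ge\int\Big(\frac m{k\tau}-C_1\Big)|h|^2 .$$
Since $C_1\le1/(k\tau)$, we get $h=0$. ∎

### 5.2 The holomorphic types

After conjugating, it remains to treat the type $\mathcal H_{p,0}$, for which $w\ge0$.

As a representation of the stabilizer $U(m)$, we have $\mathcal H_{p,0}=\bigoplus_{j\le p}\operatorname{Sym}^jH^*$. Evaluation at a point is $U(m)$-equivariant. Comparing central characters and applying Schur's lemma gives:

> $(*)$ For a $(1,1)$- or $(1,2)$-form of this type, the part containing an antiholomorphic horizontal index is $\omega_B$ wedged with a function or a vertical $(0,1)$-form.

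**Proposition 6.** *Let $\Psi\neq0$ be a smooth $(1,2)$-form of weight $w\ge0$ satisfying $(*)$. Suppose $\Psi$ and its derivatives have polynomial growth. Then $\langle\bar\Box\Psi,\Psi\rangle>\|\Psi\|^2$.*

*Proof.* We work on each ray, in a parallel adapted frame. Let $X$ be a component of $\Psi$, and let $y(t)>0$. Expand $|\nabla_{\bar0}X-\sqrt\phi\,(y'/y)X|^2\ge0$, use (5), and integrate by parts. This gives
$$\int\big(|\nabla_{\bar0}X|^2+|X|^2\big)\varpi\,dt\ge\int W|X|^2\varpi\,dt,\qquad W=\frac{(\mathcal D+1)y-\hat wy'}y .\tag{14}$$
We always choose $y'\le0$, so we may replace $\hat w$ by a lower bound. By (6), it suffices to show that $\sum W|X|^2-\langle\mathcal R\Psi,\Psi\rangle$ is positive definite at each $t>0$.

The operator $\mathcal R$ splits into blocks. On $\Psi_{I\bar J\bar L}$ with distinct indices, it acts by $K_{IJ}+K_{IL}$. For fixed $J$, on the vector $(X_I)_{I\ne J}=(\Psi_{I\bar I\bar J})$, it acts by the matrix $K_{IL}+\delta_{IL}K_{IJ}$. By $(*)$, only the following three cases occur.

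*Case 1: distinct indices.* On $\Psi_{\alpha\bar j\bar l}$ the curvature term is negative, and $y=1$ suffices.

If all three indices are vertical, then $r\ge3$, $\mathcal R\le2C_2$ and $\hat w\ge\rho_0$. Take $y=x_2$. By (4), $W>rC_2-B_2\ge2C_2$.

*Case 2: $J\in V_\perp$.* Here $\hat w\ge\rho_2$. For $I$ in $H$, in $V_\perp$, or equal to $0$, take $y=x_1$, $x_2$, or $\sqrt{x_0}$ respectively. By (4),
$$\begin{aligned}
x_1W&\ge nC_1x_1+(r-1)B_3x_2+B_1(x_0+x_1+x_2)&&(I\in H),\\
x_2W&\ge rC_2x_2+mB_3x_1+B_2x_0&&(I\in V_\perp),\\
x_0W&\ge\tfrac12A(x_0+x_2)+mB_1x_1+(r-1)B_2x_2&&(I=0).
\end{aligned}$$
Hence the quantity
$$x_{(I)}W-K_{IJ}x_{(I)}-\sum_{L\ne J}|K_{IL}|x_{(L)}$$
is bounded below, respectively, by
$$(B_1+B_3)(x_1+x_2)>0,\qquad0,\qquad(\tfrac12A+B_2)(x_2-x_0)\ge0 .$$
Now apply
$$2|X_I||X_L|\le\frac{x_{(L)}}{x_{(I)}}|X_I|^2+\frac{x_{(I)}}{x_{(L)}}|X_L|^2.$$
It shows that the form is nonnegative. Equality forces $X_\alpha=0$ and forces all the ratios $|X_I|/x_{(I)}$ to agree. So the form is positive definite.

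*Case 3: $J=0$.* Here $\hat w\ge\rho_0$. Take $y=x_{(I)}$. Let $v_1$ and $v_2$ be the root mean squares of $|X_I|/x_{(I)}$ over $H$ and $V_\perp$. By (4) and Cauchy–Schwarz, the form is at least
$$c_1v_1^2-c_2v_2^2+c_3(v_1-v_2)^2,\tag{15}$$
where
$$c_1=2\mu m\,\tau x_1B_1^2,\qquad c_2=2\mu(r-1)\,tx_2B_2^2,\qquad c_3=m(r-1)B_3x_1x_2 .$$
If $r=1$, we are done. Otherwise $k=1$, and we must show that $c_2/c_1+c_2/c_3<1$.

Lemma 2 gives $x_2\le x_1$ and $B_2\le B_1$. Therefore
$$\frac{c_2}{c_1}<\frac{r-1}m\le1-\frac1m .$$
Lemma 2 also gives $b_j\le\frac a2b_{j-1}$. Put $z=a/(2\tau)\le\frac12$. Successive terms of $\rho_2=\sum b_j\tau^{-j}$ then have ratio at most $z$. Summing, we get
$$x_2/\mu\le z\rho_2,\qquad(1-z)\tau B_2\le x_2/\mu .$$
Since $t/\tau=1-2z$,
$$\frac{c_2}{c_3}\le\frac{2\mu t\tau B_2^2}{m\rho_2x_2}\le\frac{2z(1-2z)}{m(1-z)^2}\le\frac1m .\qquad∎$$

### 5.3 End of the proof of Theorem A

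By (7), $\bar\Box h=\nu h$ with $\nu=\lambda+1-\frac12\mu w\le1$. Proposition 6, applied to $\Psi=\bar\partial h$, gives $\bar\partial h=0$. We also have $\bar\partial^*h=0$.

Let $\delta_s$ be fibre dilation by $e^s$, and put $h_s=e^{-ws}\delta_s^*h$. Then
$$\partial_sh_s=2\operatorname{Lie}_{\bar E}h_s=2\bar\partial\iota_{\bar E}h_s.$$
So $\langle h_s,h\rangle=\|h\|^2$ for all $s$.

Expand $h$ in a Taylor series in the fibre coordinates $z$. A term of total degree $j$ in $\bar z,d\bar z$ is multiplied by $e^{2js}$ in $h_s$. So as $s\to-\infty$, the forms $h_s$ converge, with a uniform polynomial bound, to the part $h_{-\infty}$ containing no $\bar z$ or $d\bar z$.

By $(*)$, $h_{-\infty}=U\omega_B$ for a function $U$ of weight $w$. It is holomorphic, because $\bar\partial h_{-\infty}=0$ and $m\geq2$. Thus
$$\|h\|^2=\langle U\omega_B,h\rangle .$$

If $w>0$, let $\partial^HU$ be the horizontal part of $\partial U$. Then $\bar\partial\partial^HU=-iwU\omega_B$, so $h=0$.

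If $w=0$, then $U$ is constant. The linear map $h\mapsto U$ is therefore injective from the space of invariant $\bar\Box$-harmonic $(1,1)$-forms to $\mathbb C$. That space contains $\operatorname{Ric}$, so $h\in\mathbb C\operatorname{Ric}$.

Together with Lemma 3, §4 and Propositions 4 and 5, this proves Theorem A. ∎

## 6. Proof of Theorem C

Fix $k\geq2$ and take $m=kr$, so that $a=1/k$. Let $\Psi=\bar\partial(t\operatorname{Ric})=\bar\partial t\wedge\operatorname{Ric}$.

We have $\nabla''\bar\partial t=0$. For $J\ne0$, the form $\nabla_{\bar J}\operatorname{Ric}$ is proportional to $R_{I\bar L0\bar J}$, so it is divisible by $\bar\partial t$. Hence $\nabla_{\bar J}\Psi=0$ for $J\ne0$.

Equality holds in (14), and in the derivation of (15), with $v_1=v_2=\sqrt\phi$. Neither used $k=1$. Therefore
$$\langle(\bar\Box-1)\Psi,\Psi\rangle=\text{const}\cdot\int_0^\infty\phi\,(c_1-c_2)\,\varpi\,dt .\tag{16}$$

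Let $r\to\infty$. Lemma 1 gives $k<\mu<k+1$. The recursion (3), which holds for all $k$, gives $e_1/b_1\to1/k$. Also $b_j,e_j\le a^{j-1}b_1$ for $j\ge2$. So for $t\ge1$,
$$c_1/c_2=k^{-2}+o(1)+O(1/t),$$
where the last term is uniform in $r$. Fix $t_0$ so that $c_1\le c_2/2$ for $t\ge t_0$ and $r$ large.

On $[0,t_0]$ we have $\phi c_1\le Cr^6b_1^3$. On $[2t_0,3t_0]$ we have $\phi c_2\ge b_1^3/C$. The weight $\varpi$ on the second interval exceeds that on the first by a factor of at least $2^r/C$. So (16) is negative for large $r$.

Expanding $t\operatorname{Ric}$ in eigenforms now gives a real $(1,1)$-form $h$ of weight $0$ with $\bar\partial h\ne0$ and $\bar\Box h=\nu h$, where $0<\nu<1$. Since $\Box\ge1$ on $(1,0)$-forms, $\bar\partial^*h=0$. So $\operatorname{div}_fh=0$. By (7), $Lh=2(1-\nu)h$, and this eigenvalue lies in $(0,2)$. Thus $h$ is an unstable direction orthogonal to $\operatorname{Ric}$. ∎

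## 7. Proof of Theorem B

The passage from linear to dynamical stability is due to [Sh, KO], building on [St]. Their theorems are stated in dimension four, so we include a proof, by modulation as in [Sh].

In this section $t$ denotes time. Besides Theorem A, we use the following properties of the conical end:
$$|\nabla f|^2=2f+O(1),\qquad|\nabla^2f|\le C,\qquad|\nabla^j\operatorname{Rm}|\le C_jf^{-1-j/2}.$$

Let $\varphi_s$ be the flow of $\nabla f$, with $e^{-2s}=1-2t$. The Ricci flow $\bar G(t)=e^{-2s}\varphi_s^*\bar g$ converges smoothly off the zero section as $t\to\frac12$. Glue $\bar G(t)$ into a closed manifold with a fixed cutoff, and multiply by $e^{2s}$. For large $s$ this gives a metric $\hat g$ as in the theorem, which proves its last assertion.

**Step 1: removing the symmetry modes.** By Theorem A, the nonnegative eigenspace of $L$ has an orthonormal basis consisting of $h_0\in\mathbb R\operatorname{Ric}$ and tensors $h_i=\operatorname{Lie}_{Y_i}\bar g$ with $Y_i\in H^1(e^{-f})$. For large $K$ and some $\gamma\in(0,\frac12)$,
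$$-\langle Lu,u\rangle+K\sum_{i\ge0}\langle u,h_i\rangle^2\ge4\gamma\|u\|_{H^1}^2 .\tag{17}$$
This persists, with smaller $\gamma$, when the $Y_i$ are cut off far out. So assume they have compact support.

**Step 2: the modified flow.** Let $\chi$ be a cutoff equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. Put
$$\hat G(t)=\chi(f/R)\bar G(t)+(1-\chi(f/R))\hat g .$$
Outside $\Omega_{R/4}$ we have $|\operatorname{Rm}(\hat G)|+|\partial_t\hat G|\le C\delta$. Solve
$$\partial_tG=(1+\alpha)\big(-2\operatorname{Ric}(G)+\operatorname{Lie}_WG\big)+\operatorname{Lie}_ZG,\qquad G(0)=g_0,\tag{18}$$
where $W$ is the DeTurck field of $G$ relative to $\hat G$.

To define $\alpha(t)$ and $Z$, write $G=e^{-2s}\varphi_s^*(\bar g+h)$ on $\Omega_{R/2}$. In these rescaled coordinates put $\eta=\chi(4e^{-s}f/R)$ and $u=\eta h$. Then set
$$2\alpha\operatorname{Ric}_{\bar g}=K\langle u,h_0\rangle h_0,\qquad Y=-K\sum_{i\ge1}\langle u,h_i\rangle Y_i,\qquad Z=e^{2s}\varphi_s^*Y .$$

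These coefficients are bounded linear functionals of $G-\hat G\in C^0$, so the usual contraction argument gives short-time existence. Fix a small $\epsilon>0$. By the interior estimates for the Ricci–DeTurck flow [Si], the solution continues as long as $t<\frac12$ and $|G-\hat G|\le\epsilon$. Assume this bound for now. Then, with $g=\bar g+h$,
$$\partial_sh=Lh-K\sum\langle u,h_i\rangle h_i+\operatorname{div}(\mathsf A\nabla h)+\operatorname{Lie}_Yh+O\big(|\nabla h|^2+\epsilon f^{-1}|h|\big).\tag{19}$$
Here $\mathsf A=(1+\alpha)g^{-1}-\bar g^{-1}=O(\epsilon)$ and $\|Y\|_{C^1}=O(\epsilon)$.

**Step 3: weighted decay.** Pair (19) with $\eta^2h$. Use (17) and the standard inequality $\|\,|\nabla f|u\|\le C\|u\|_{H^1}$.

The nonlinear terms contribute at most $C\epsilon\|u\|_{H^1}^2$. The cutoff terms contribute at most $C\int_{\{f\ge Re^s/8\}}e^{-f}$. So for small $\epsilon$ and $\delta$,
$$\tfrac d{ds}\|u\|^2\le-4\gamma\|u\|^2+\delta^2e^{-2s}.$$
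Hence
$$\|u\|+|\alpha|+\|Y\|_{C^1}\le C\delta e^{-\gamma s}.\tag{20}$$

**Step 4: the uniform bound.** Let $v=|G-\hat G|_{\hat G}^2$, and define
$$\mathcal P=e^{-2s}\big(\partial_t-(1+\alpha)G^{ab}\hat\nabla_a\hat\nabla_b-Z\big).$$
In rescaled coordinates, $\mathcal P=\partial_s-(1+\alpha)g^{ab}\nabla_a\nabla_b+\nabla f-Y$. Below, $f$ is evaluated in these coordinates. By (18)–(20),
$$\begin{aligned}
\mathcal Pv&\le-|\nabla h|^2+C_0f^{-1}(v+\delta^2e^{-2\gamma s})&&\text{on }\Omega_{R/2},\\
\mathcal Pv&\le C_0\delta e^{-2s}\sqrt v&&\text{off }\Omega_{R/4}.
\end{aligned}$$

For $s\le1$ the maximum principle gives $v\le C\delta^2$. Writing the first inequality in divergence form costs only $O(\epsilon|\nabla h|^2)$. So Moser's local estimate and (20) give, for fixed $f_0$ and small $\delta$,
$$v\le C(f_0)\delta^2e^{-2\gamma s}\quad\text{on }\{f\le f_0\}.$$

On the rest of $X$ we use the barrier
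$$\bar v=C_*\delta^2\big(3-e^{-2s}-5C_0\tilde\chi/f\big).$$
Here $\tilde\chi$ is a time-independent cutoff, equal to $1$ on $\Omega_{R/4}$ and supported in $\Omega_{R/2}$.

Choose $f_0\ge5C_0$ so large that $\mathcal P(-1/f)\ge1/f$ on $\{f\ge f_0\}$. Then
$$\mathcal P\bar v\ge5C_0C_*\delta^2/f\quad\text{on }\Omega_{R/4}\cap\{f\ge f_0\}.$$
Off $\Omega_{R/4}$ we have $\mathcal P(\tilde\chi/f)=O(\delta e^{-2s})$, so $\mathcal P\bar v\ge C_*\delta^2e^{-2s}$ there.

Take $C_*$ large, and then $\delta$ small. These inequalities exclude a first contact of $v$ with $\bar v$. Hence $v\le3C_*\delta^2<\epsilon^2/2$, and the solution exists on $[0,\frac12)$.

**Step 5: conclusion.** The interior estimates and (20) give $\|h\|_{C^j(K)}\le C_{j,K}e^{-\gamma s}$ on compact sets. They also give $|\operatorname{Rm}(G)|\le C/(1-2t)$, and smooth convergence of $G$ off the zero section.

Equation (18) becomes the Ricci flow after a diffeomorphism and the time change $t'=\int_0^t(1+\alpha)$. By (20),
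$$2(T-t')=(1-2t)\big(1+O(e^{-\gamma s})\big).$$
This proves the stated convergence, with $\vartheta=\gamma/2$.

Finally, in rescaled coordinates the points of the Ricci flow move with velocity $\nabla f+o(1)$ on compact sets. For large $s$ this velocity points outward along $\{f=f_0\}$. So the compact subsets of $X$ corresponding to $\{f\le f_0\}$ eventually decrease with time. Take $p$ in their intersection. ∎
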